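\documentclass[11pt]{article}
\renewcommand{\baselinestretch}{1.2}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{rems}{Remarks}
\newtheorem*{exs}{Examples}
\newenvironment{remarks}{\begin{rems}\begin{enumerate}}{\end{enumerate}\end{rems}}
\newenvironment{examples}{\begin{exs}\begin{enumerate}}{\end{enumerate}\end{exs}}
\newenvironment{items}{\begin{enumerate}[\rm (i)]}{\end{enumerate}}
\newcommand{\comps}{{\mathbb C}}
\newcommand{\posints}{{\mathbb N}}
\newcommand{\cont}{{\mathfrak c}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\GCH}{{\rm GCH}}
\newcommand{\ZFC}{{\rm ZFC}}
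\newcommand{\Sp}{{\rm (S)}}

\title{Discontinuous homomorphisms from commutative \\
Banach algebras of arbitrary cardinality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Under the continuum hypothesis, every infinite-dimensional, separable, commutative Banach algebra is the domain of a discontinuous homomorphism. We show that, once a single Cohen real is added to a model of the continuum hypothesis, this is true of \emph{every} infinite-dimensional, commutative Banach algebra. Consequently, the assertion that each such algebra carries an incomplete algebra norm is independent of \ZFC. The proof rests on a dichotomy valid in every Cohen extension: an infinite-dimensional, unital, commutative Banach algebra has a non-closed ideal of finite codimension or a non-maximal prime ideal with a quotient of cardinality $2^{\aleph_0}$. An example in \ZFC\ shows that the second alternative can fail even if the radical is not nil.
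\end{abstract}

\section*{Introduction}

I.\ Kaplansky proved in \cite{Kap} that every algebra norm on $C(X)$, where $X$ is a compact Hausdorff space, dominates the uniform norm. This raised the question whether all homomorphisms from $C(X)$ into Banach algebras are continuous. The answer depends on set theory. Assuming the continuum hypothesis (\CH), H.\ G.\ Dales (\cite{Dal2}) and J.\ Esterle (\cite{Est1}) constructed discontinuous homomorphisms for every infinite $X$, whereas R.\ M.\ Solovay and W.\ H.\ Woodin showed that there are models of \ZFC\ without any (see \cite{DW}).

It was soon asked whether $C(X)$ can be replaced by an arbitrary infinite-dimensional, commutative Banach algebra $A$. Under \CH, there is a discontinuous homomorphism from $A$ if the character space of $A$ is infinite (\cite{Dal1}), if $A$ is separable, and if $A$ has a non-maximal prime ideal $P$ with $|A/P| = 2^{\aleph_0}$ (\cite{Est2}; for a full account, see \cite[Section 5.7]{Dal3}). These results leave out the radical algebras of cardinality greater than $2^{\aleph_0}$. Such an algebra has no characters with which to map it into something small, and a homomorphism defined on a separable subalgebra need not extend. Dales and V.\ Runde record in \cite{DR} that it is open whether a prime ideal $P$ as above always exists, and the later work of H.\ L.\ Pham (\cite{Pha}) also imposes a cardinality condition. As far as we know, it has not been excluded that one could construct, in \ZFC, an infinite-dimensional, commutative Banach algebra all of whose homomorphisms are continuous.

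We show that no such construction is possible: if a Cohen real is added to a model of \CH, then, in the resulting model, every infinite-dimensional, commutative Banach algebra admits a discontinuous homomorphism. The general statement is therefore independent of \ZFC. We do not derive it from \CH\ alone, and we do not know if that can be done.

Our approach treats the search for a small quotient as a colouring problem. We colour a radical Banach algebra with $2^{\aleph_0}$ colours, identify elements of the same colour, and have to ensure that some element $a$ does not become nilpotent. If the powers of $a$ decay slowly enough, then characters of an ultrapower solve very large finite parts of this problem with very few colours. In a Cohen extension, that is enough to solve all of it. For this last step, we split a hypergraph in the extension into hypergraphs from the ground model, a device that P.\ Komj\'ath and S.\ Shelah used for graphs in their work on Taylor's problem (\cite{KS2}). We also show, in \ZFC, that the prime ideal condition of \cite{DR} can fail for an algebra whose radical is not nil.

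\section{Preliminaries}

We follow \cite{Dal3} for Banach algebras and \cite{Kun} for forcing. All algebras are complex, $\posints = \{1,2,\ldots\}$, and $\cont = 2^{\aleph_0}$. We write $R^\#$ for the unitization of an algebra $R$, and $R^2$ for the linear span of its products. If $R$ is a Banach algebra, $B_r$ stands for its closed ball of radius $r$ about $0$.

We repeatedly use the following elementary fact. If $J$ is an ideal of a unital, commutative algebra, and if $\Sigma$ is a non-empty, multiplicatively closed set disjoint from $J$, then some prime ideal contains $J$ and is disjoint from $\Sigma$.

\begin{definition}
A \emph{small prime} of a unital, commutative Banach algebra $A$ is a non-maximal prime ideal $P$ such that $|A/P| = \cont$.
\end{definition}

Every non-zero complex algebra has at least $\cont$ elements, so only the inequality $|A/P| \leq \cont$ ever requires proof. The one deep result that we need is the following (\cite{Est2}; see also \cite{DR} and \cite[Section 5.7]{Dal3}):

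\begin{theorem} \label{esterle}
Assume \CH, and let $A$ be a unital, commutative Banach algebra with a small prime. Then there is a discontinuous homomorphism from $A$ into a Banach algebra.
\end{theorem}

For a commutative Banach algebra $R$ and $n \in \posints$, let $\sigma_n := \sup \{ \| x^n \| : x \in B_1 \}$. Since $\sigma_{m+n} \leq \sigma_m \sigma_n$, the limit
\[
  \delta(R) := \lim_{n \to \infty} \sigma_n^{1/n} = \inf_{n \in \posints} \sigma_n^{1/n} \in [0,1]
\]
exists. The algebras with $\delta(R) = 0$ are called \emph{topologically nilpotent} (see \cite{Dix}).

\begin{examples}
\item The weighted convolution algebra $\ell^1(\posints, e^{-n^2})$ is topologically nilpotent.
\item The Volterra algebra $R = L^1[0,1]$ is radical, but $\delta(R) = 1$.
\end{examples}

If $\U$ is a free ultrafilter on $\posints$, the \emph{ultrapower} $R_\U$ is the quotient of $\ell^\infty(\posints,R)$ by the ideal of sequences that tend to zero along $\U$. It is a commutative Banach algebra, and it contains $R$ as the classes of constant sequences. The class of a bounded sequence $(x_l)_l$ is denoted by $\boldsymbol{x}$, so that $\| \boldsymbol{x} \| = \lim_\U \| x_l \|$.

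Next, we describe the colouring problems that will occur.

\begin{definition}
A \emph{system} on a set $X$ is a subset $E$ of $(X \times X)^k$ for some $k \in \posints$. Let $Y \subset X$. A map $\pi$ defined on $Y$ is an \emph{$E$-colouring} of $Y$ if, for each $((x_1,y_1), \ldots, (x_k,y_k)) \in E \cap (Y \times Y)^k$, there is $i \in \{1, \ldots, k\}$ with $\pi(x_i) \neq \pi(y_i)$. The values of $\pi$ are its \emph{colours}.
\end{definition}

\begin{definition}
Let $f \colon \posints \to \posints$. A system $E$ on $X$ is \emph{$f$-sparse} if, for all sufficiently large $m \in \posints$, every subset of $X$ with at most $f(m)$ elements has an $E$-colouring with at most $m$ colours.
\end{definition}

\begin{examples}
\item For $k=1$, a symmetric, irreflexive system is a graph, and its colourings are the usual proper vertex colourings.
\item A system that admits a colouring with finitely many colours is $f$-sparse for every $f$.
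\item For every $f$, there is an $f$-sparse graph of uncountable chromatic number. This is a theorem of C.\ Lambie-Hanson (\cite[Theorem A]{LH}).
\end{examples}

\begin{definition}
The \emph{sparseness principle} \Sp\ is the following statement: there is $f \colon \posints \to \posints$ such that, for every set $X$ and every $f$-sparse system $E$ on $X$, there is an $E$-colouring of $X$ with at most $\cont$ colours.
\end{definition}

By the last example, $\cont$ cannot be replaced by $\aleph_0$ here.

\section{Small primes in a Cohen extension}

We take Cohen forcing to be the set of finite sequences in $\posints$, ordered by extension, and identify a generic filter with the function $c \colon \posints \to \posints$ that it determines. Forcing enters our arguments only through the next proposition.

\begin{proposition} \label{cohen}
Let $W$ be a model of \ZFC, and let $c$ be a Cohen real over $W$. Then \Sp\ holds in $W[c]$, with $f = c$.
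\end{proposition}

\begin{proof}
We work in $W[c]$. Let $E \subset (X \times X)^k$ be $c$-sparse. There is no loss of generality in supposing that $X$ is an ordinal. Choose a name $\dot{E} \in W$ for $E$. For $n \in \posints$, let $p_n := (c(1), \ldots, c(n))$ and
\[
  E_n := \{ e \in (X \times X)^k : p_n \Vdash \check{e} \in \dot{E} \}.
\]
By the forcing theorem, each $E_n$ belongs to $W$, and $E = \bigcup_{n=1}^\infty E_n$.

Fix $n \in \posints$. We claim that there is $m \in \posints$ such that every finite subset of $X$ has an $E_n$-colouring with at most $m$ colours. Assume otherwise. For each $m \in \posints$, we can then define $g(m)$ as the least cardinality of a finite subset of $X$ without such a colouring. The finite subsets of $X$, the maps from them into $\{1, \ldots, m\}$, and $E_n$ all lie in $W$, so that $g \in W$. For each $m_0 \in \posints$, the conditions $p$ with $p(m) \geq g(m)$ for some $m \geq m_0$ form a dense set in $W$. Hence, $c(m) \geq g(m)$ for infinitely many $m$. For any such $m$, some set with at most $c(m)$ elements has no $E_n$-colouring with at most $m$ colours, and thus no $E$-colouring with at most $m$ colours. This contradicts the $c$-sparseness of $E$ and proves the claim.

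Let $m$ be as in the claim. Each member of $E_n$ imposes a closed condition on the compact space $\{1, \ldots, m\}^X$, and any finitely many of these conditions can be met. As in \cite{dBE}, we obtain an $E_n$-colouring $\pi_n \colon X \to \{1, \ldots, m\}$. Finally,
\[
  X \to \posints^\posints, \quad x \mapsto (\pi_n(x))_{n=1}^\infty
\]
is an $E$-colouring with at most $\cont$ colours.
\end{proof}

We now turn to Banach algebras. Three lemmas, all of them in \ZFC, are needed. The first is a variant of the non-factorization results for topologically nilpotent algebras in \cite{Dix}.

\begin{lemma} \label{sep}
Let $R$ be a commutative Banach algebra with $\delta(R) = 0$, and let $F$ be a finite-dimensional subspace such that $R = F + R^2$. Then the subalgebra generated by $F$ is dense in $R$.
\end{lemma}

\begin{proof}
Let $\tau_n := \sup \{ \| x_1 \cdots x_n \| : x_1, \ldots, x_n \in B_1 \}$. The sequence $(\tau_n)_n$ is non-increasing. The polarization identity
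\[
  n! \, x_1 \cdots x_n = 2^{-n} \sum_{\epsilon_1, \ldots, \epsilon_n = \pm 1} \epsilon_1 \cdots \epsilon_n \, (\epsilon_1 x_1 + \cdots + \epsilon_n x_n)^n
\]
gives $\tau_n \leq \frac{n^n}{n!} \sigma_n \leq e^n \sigma_n$, so that $\tau_n^{1/n} \to 0$.

Let $R \hat{\otimes} R$ be the projective tensor product. The bounded linear map from $F \oplus (R \hat{\otimes} R)$ to $R$ given by inclusion and multiplication is surjective. By the open mapping theorem, there is $K \geq 1$ such that each $x \in B_1$ can be written as
\begin{equation} \label{dec}
  x = v + \sum_{i=1}^\infty y_i z_i
  \qquad\text{with}\qquad v \in F
  \quad\text{and}\quad
  \| v \| + \sum_{i=1}^\infty \| y_i \| \| z_i \| \leq K.
\end{equation}

Let $D$ be the closed subalgebra generated by $F$. For integers $s,t \geq 0$ with $s + t \geq 1$, set
\[
  d(s,t) := \sup \{ \operatorname{dist}(v_1 \cdots v_s x_1 \cdots x_t, D) : v_i \in F \cap B_1, \, x_i \in B_1 \}.
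\]
Then $d(s,0) = 0$ and $d(s,t) \leq \tau_{s+t}$. Applying (\ref{dec}) to $x_1$, we see that
\[
  d(s,t) \leq K \max \{ d(s+1,t-1), \, d(s,t+1) \} \qquad (t \geq 1).
\]

Fix $n \in \posints$. Starting at $(0,1)$, apply this inequality $2n$ times, each time moving to a pair at which the maximum is attained. If the second coordinate ever becomes zero, then $d(0,1) = 0$. Otherwise, we make $s$ moves of the first kind and $2n-s$ of the second, and arrive at $(s,t)$ with $t = 1 + 2n - 2s \geq 1$. Then $s \leq n$, and so $s + t = 1 + 2n - s > n$. In either case, $d(0,1) \leq K^{2n} \tau_n$. Letting $n \to \infty$, we obtain $d(0,1) = 0$, i.e.\ $D = R$.
\end{proof}

Let $R$ be a commutative Banach algebra, let $a \in R$, and let $j \in \posints$. We define a system $E_j(a)$ on $R$ as the set of all $((x_1,y_1), \ldots, (x_j,y_j)) \in (B_j \times B_j)^j$ for which there are $z_1, \ldots, z_j \in B_j$ with
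\[
  a^j = \sum_{i=1}^j (x_i - y_i) z_i.
\]
The point of the second lemma is that the number $M$ of colours does not depend on the size $N$ of the sets to be coloured.

\begin{lemma} \label{step}
Let $R$ be a commutative, radical Banach algebra with $\delta := \delta(R) > 0$. Let $t \in (0,1]$, and let $s, M \in \posints$ be such that $\{ \lambda \in \comps : |\lambda| \leq s \}$ can be partitioned into at most $M$ sets of diameter less than $s^{-2} (t\delta/2)^s$. Then, for every $b \in R$ and $N \in \posints$, there is $u \in B_1$ with the following property: whenever
\[
  \| a - b - tu \| \leq \frac{t\delta}{2}, \qquad j \leq s, \qquad Y \subset B_s, \qquad\text{and}\qquad |Y| \leq N,
\]
the set $Y$ has an $E_j(a)$-colouring with at most $M$ colours.
\end{lemma}

\begin{proof}
For $l \in \posints$, choose $u_l \in B_1$ with $\| u_l^l \| \geq \delta^l/2$, and fix a free ultrafilter $\U$ on $\posints$. For $n \leq l$ and $q := \lfloor l/n \rfloor$, we have
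\[
  \| u_l^n \|^q \geq \| u_l^l \| \geq \frac{\delta^l}{2}.
\]
Letting $l \to \infty$ with $n$ fixed, we get $\| \boldsymbol{u}^n \| \geq \delta^n$. The spectral radius of $\boldsymbol{u}$ is thus at least $\delta$, so there is a character $\chi$ of $R_\U$ with $|\chi(\boldsymbol{u})| \geq \delta$. As $R$ is radical, $\chi(b) = 0$.

Assume that no $u_l$ has the required property, and let $a_l$, $j_l$, and $Y_l$ witness the failure of $u_l$. The set $Y_l$ is not empty, so we may list it as $y_{1,l}, \ldots, y_{N,l}$, allowing repetitions. The sequences $(a_l)_l$ and $(y_{r,l})_l$ are bounded and define elements $\boldsymbol{a}$ and $\boldsymbol{y}_r$ of $R_\U$. Since $\| \chi \| \leq 1$, we have $|\chi(\boldsymbol{y}_r)| \leq s$ and
\begin{equation} \label{low}
  |\chi(\boldsymbol{a})| \geq t |\chi(\boldsymbol{u})| - \frac{t\delta}{2} \geq \frac{t\delta}{2}.
\end{equation}

Fix a partition of the disc as in the statement, and let $\gamma(r) \in \{1, \ldots, M\}$ be the number of the piece containing $\chi(\boldsymbol{y}_r)$. Define $\pi_l \colon Y_l \to \{1, \ldots, M\}$ by $\pi_l(y) := \gamma(r)$, where $r$ is the least index with $y = y_{r,l}$. By assumption, $\pi_l$ is not an $E_{j_l}(a_l)$-colouring. Hence, for $i = 1, \ldots, j_l$, there are $r_i, r_i' \in \{1, \ldots, N\}$ with $\gamma(r_i) = \gamma(r_i')$, and $z_{i,l} \in B_s$, such that
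\[
  a_l^{j_l} = \sum_{i=1}^{j_l} (y_{r_i,l} - y_{r_i',l}) z_{i,l}.
\]
There are only finitely many possibilities for $j_l$ and the indices $r_i, r_i'$, so they are independent of $l$ on some set in $\U$. Let $j$ be the common value of $j_l$ there, and put $z_{i,l} := 0$ for $l$ outside this set. Then
\[
  \boldsymbol{a}^j = \sum_{i=1}^j (\boldsymbol{y}_{r_i} - \boldsymbol{y}_{r_i'}) \boldsymbol{z}_i.
\]
Applying $\chi$ and using (\ref{low}), we arrive at
\[
  \left( \frac{t\delta}{2} \right)^s \leq |\chi(\boldsymbol{a})|^j
  \leq s \sum_{i=1}^j |\chi(\boldsymbol{y}_{r_i}) - \chi(\boldsymbol{y}_{r_i'})|
  < \left( \frac{t\delta}{2} \right)^s,
\]
which is absurd.
\end{proof}

G.\ R.\ Allan and A.\ M.\ Sinclair found elements whose powers decay arbitrarily slowly in non-zero radical Banach algebras with a bounded approximate identity (\cite{AS}). The third lemma produces elements that are slow in the combinatorial sense we need.

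\begin{lemma} \label{slow}
Let $R$ be a commutative, radical Banach algebra with $\delta(R) > 0$, and let $f \colon \posints \to \posints$. Then there is $a \in B_1$ such that $E_j(a)$ is $f$-sparse for every $j \in \posints$.
\end{lemma}

\begin{proof}
Let $\delta := \delta(R)$ and $t_s := (\delta/3)^s$. As $\delta \leq 1$, we have
\begin{equation} \label{tail}
  \sum_{r = s+1}^\infty t_r \leq \frac{t_s \delta}{2} \qquad (s \geq 0).
\end{equation}
Choose positive integers $M_1 < M_2 < \cdots$ such that $t_s$, $s$, and $M_s$ satisfy the hypothesis of Lemma \ref{step}, and let
\[
  N_s := \max \{ f(m) : m \leq M_{s+1} \}.
\]
Set $a_0 := 0$. Given $a_{s-1}$, apply Lemma \ref{step} with $t = t_s$, $M = M_s$, $b = a_{s-1}$, and $N = N_s$. Call the resulting element $u_s$, and set $a_s := a_{s-1} + t_s u_s$. By (\ref{tail}), the limit $a := \lim_s a_s$ exists, lies in $B_1$, and satisfies
\[
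  \| a - a_{s-1} - t_s u_s \| \leq \frac{t_s \delta}{2} \qquad (s \in \posints).
\]

Let $j \in \posints$, let $m \geq M_j$, and let $Y \subset R$ have at most $f(m)$ elements. There is $s \geq j$ with $M_s \leq m < M_{s+1}$, and then $|Y| \leq N_s$. By the choice of $u_s$, the set $Y \cap B_s$ has an $E_j(a)$-colouring with at most $M_s \leq m$ colours. The points of $Y \setminus B_s$ occur in no member of $E_j(a)$ and can be given any of these colours.
\end{proof}

\begin{proposition} \label{radical}
Assume \Sp, and let $R$ be a commutative, radical Banach algebra that is not topologically nilpotent. Then $R^\#$ has a small prime.
\end{proposition}

\begin{proof}
Let $f$ be as in \Sp, and let $a$ be as in Lemma \ref{slow}. For each $j \in \posints$, there is an $E_j(a)$-colouring $\pi_j$ of $R$ with at most $\cont$ colours. The map $\pi := (\pi_j)_{j=1}^\infty$ takes at most $\cont^{\aleph_0} = \cont$ values. Let $J$ be the ideal of $R^\#$ generated algebraically by
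\[
  \{ x - y : x,y \in R, \, \pi(x) = \pi(y) \}.
\]
The coset of $x \in R$ modulo $J$ is determined by $\pi(x)$, so that $|R^\#/J| \leq \cont$.

Assume that $a^n \in J$ for some $n \in \posints$, say
\[
  a^n = \sum_{i=1}^k (x_i - y_i) w_i
\]
with $x_i, y_i \in R$, $\pi(x_i) = \pi(y_i)$, and $w_i \in R^\#$. Choose an integer $j$ greater than $n$, $k$, and all the numbers $\| x_i \|$, $\| y_i \|$, and $\| w_i a \|$. Set $z_i := w_i a^{j-n}$ for $i \leq k$, and $x_i := y_i := z_i := 0$ for $k < i \leq j$. As $\| a \| \leq 1$, all $z_i$ lie in $B_j$, and $a^j = \sum_{i=1}^j (x_i - y_i) z_i$. Thus, $((x_1,y_1), \ldots, (x_j,y_j))$ belongs to $E_j(a)$, although $\pi_j(x_i) = \pi_j(y_i)$ for every $i$. This is a contradiction.

Consequently, there is a prime ideal $P \supset J$ with $a \notin P$. The only maximal ideal of $R^\#$ is $R$, which contains $a$. Hence, $P$ is a small prime.
\end{proof}

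Together with Lemma \ref{sep}, this yields the dichotomy on which everything else depends:

\begin{theorem} \label{dich}
Assume \Sp, and let $A$ be an infinite-dimensional, unital, commutative Banach algebra. Then at least one of the following holds:
\begin{items}
\item $A$ has a non-closed ideal of finite codimension;
\item $A$ has a small prime.
\end{items}
\end{theorem}

\begin{proof}
Suppose first that $A$ has distinct characters $\phi_1, \phi_2, \ldots$; this case is classical. Let $J := \bigcap_n \ker \phi_n$. Since $A/J$ embeds into $\comps^\posints$, it has cardinality $\cont$. By Baire's theorem, some $b \in A$ lies in none of the closed hyperplanes $\ker(\phi_m - \phi_n)$ with $m \neq n$. Then $J$ is disjoint from the multiplicatively closed set $\{ p(b) : p \neq 0 \text{ a polynomial} \}$, and so is some prime ideal $P \supset J$. Every maximal ideal contains an element of the form $b - \lambda 1$. Hence, $P$ is a small prime.

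Suppose now that $A$ has only finitely many characters. By \v{S}ilov's idempotent theorem, $A$ is a finite direct sum of unital Banach algebras with one character each. One of the summands is infinite-dimensional, and both (i) and (ii) pass from a summand to $A$ by taking preimages. We may thus suppose that $A = R^\#$, where $R$ is radical and infinite-dimensional.

If $R^2$ has infinite codimension in $R$, there is a discontinuous linear functional on $R$ that vanishes on $R^2$. Indeed, if $R^2$ is not closed, we take a functional that vanishes on $R^2$, but not on its closure; if $R^2$ is closed, we use a discontinuous functional on the infinite-dimensional Banach space $R/R^2$. The kernel of the functional is a non-closed ideal of codimension two in $A$, so (i) holds.

It remains to consider the case where $R = F + R^2$ with $\dim F < \infty$. If $\delta(R) > 0$, then (ii) holds by Proposition \ref{radical}. If $\delta(R) = 0$, then $F$ generates a dense subalgebra of $R$ by Lemma \ref{sep}. In particular, $A$ is separable and has cardinality $\cont$. Moreover, some $v \in F$ is not nilpotent, since otherwise that dense subalgebra would be finite-dimensional. A prime ideal of $A$ not containing $v$ differs from $R$ and is therefore a small prime.
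\end{proof}

If the radical of $A$ is nil and of finite codimension, all prime ideals of $A$ are maximal, so (ii) fails for a trivial reason. We close this section by showing that it can also fail in the presence of many non-maximal prime ideals. This gives a negative answer, in \ZFC, to the question from \cite{DR} even after the trivial cases are excluded.

\begin{proposition} \label{example}
Let $\kappa$ be an infinite cardinal. Then there is a commutative, radical Banach algebra $R$ that is not nil and satisfies $|R^\#/P| \geq \kappa$ for every non-maximal prime ideal $P$ of $R^\#$.
\end{proposition}

\begin{proof}
Let $\mathbb{K}$ be the field of rational functions over $\comps$ in indeterminates $\zeta_\alpha$ for $\alpha < \kappa$, and let
\[
  S := \{ 1 \} \cup \{ \zeta_\alpha : \alpha < \kappa \} \cup \{ (\zeta_\alpha - \zeta_\beta)^{-1} : \alpha < \beta < \kappa \}.
\]
For $j \in \posints$, let $S_j$ be the set of products of $j$ members of $S$, and let $L_j$ be its linear span. Define a seminorm on $L_j$ by
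\[
  p_j(r) := \inf \left\{ \sum_i |\lambda_i| : r = \sum_i \lambda_i s_i \text{ with } s_i \in S_j \right\},
\]
where the sums are finite. Then $p_{i+j}(rr') \leq p_i(r) p_j(r')$ for $r \in L_i$ and $r' \in L_j$. As $1 \in S$, we also have $L_j \subset L_{j+1}$ and $p_{j+1} \leq p_j$ on $L_j$.

We claim that $p_j(1) > 0$. Let $r \in \mathbb{K}$ involve only $\zeta_{\alpha_1}, \ldots, \zeta_{\alpha_n}$, where $\alpha_1 < \cdots < \alpha_n$. Take the constant term of the Laurent expansion of $r$ in $\zeta_{\alpha_n}$ at zero, do the same to the result with $\zeta_{\alpha_{n-1}}$, and continue until a number $\phi(r)$ is left. Unused indeterminates have no effect, so $\phi$ is a well defined linear functional on $\mathbb{K}$ with $\phi(1) = 1$. Moreover, $\phi(r)$ does not change if the indeterminates in $r$ are relabelled in an order preserving way. Up to such relabelling, $S_j$ is finite. Hence, $\phi$ is bounded on $S_j$, and the claim follows.

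Let $R_0$ consist of the polynomials $x = \sum_{n \geq 1} r_n T^n \in \mathbb{K}[T]$ with $r_n \in L_{2n-1}$, and set
\[
  \| x \| := \sum_{n \geq 1} e^{-n^2} p_{2n-1}(r_n).
\]
Since $1 + (2m-1) + (2n-1) = 2(m+n) - 1$, we have
\begin{equation} \label{mult}
  sxy \in R_0 \qquad\text{and}\qquad \| sxy \| \leq \| x \| \| y \| \qquad (s \in S, \, x,y \in R_0).
\end{equation}
In particular, $R_0$ is a seminormed algebra; let $R$ be its Hausdorff completion. For $r \in L_{2n-1}$ and $q \in \posints$, we have $\| (rT^n)^q \| \leq e^{-n^2q^2} p_{2n-1}(r)^q$. The elements $rT^n$ are thus quasinilpotent and span a dense subspace, so $R$ is radical. By the claim, $T$ is not nilpotent in $R$.

By (\ref{mult}), each map $(x,y) \mapsto sxy$ with $s \in S$ induces a bounded bilinear map $\mu_s \colon R \times R \to R$. Let $P$ be a non-maximal prime ideal of $R^\#$, choose $x \in R \setminus P$, and set $x_\alpha := \mu_{\zeta_\alpha}(x,x)$. For $\alpha < \beta < \kappa$, the identity
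\[
  (x_\alpha - x_\beta) \, \mu_{(\zeta_\alpha - \zeta_\beta)^{-1}}(x,x) = x^4
\]
holds, because it is true for $x \in R_0$ and both sides are continuous in $x$. Since $x^4 \notin P$, the elements $x_\alpha$ are pairwise distinct modulo $P$.
\end{proof}

\section{Discontinuous homomorphisms and incomplete norms: an application}

Theorem \ref{dich} makes no use of the continuum hypothesis. When \CH\ is added, each of its two alternatives produces a discontinuous homomorphism.

\begin{theorem} \label{main}
Assume \CH\ and \Sp, and let $A$ be a commutative Banach algebra. Then the following are equivalent:
\begin{items}
\item $A$ is finite-dimensional;
\item every algebra norm on $A$ is complete;
\item every homomorphism from $A$ into a Banach algebra is continuous.
\end{items}
\end{theorem}

\begin{proof}
(i) $\Longrightarrow$ (ii) is clear.

(ii) $\Longrightarrow$ (iii): If $\theta$ is a homomorphism from $A$ into a Banach algebra, then $x \mapsto \| x \| + \| \theta(x) \|$ is an algebra norm on $A$ that dominates the given one. It is complete by (ii), so the two norms are equivalent by the open mapping theorem. Hence, $\theta$ is continuous.

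(iii) $\Longrightarrow$ (i): Suppose that $A$ is infinite-dimensional, and apply Theorem \ref{dich} to $A^\#$. If $A^\#$ has a non-closed ideal $I$ of finite codimension, the quotient map onto the finite-dimensional Banach algebra $A^\#/I$ is a discontinuous homomorphism. If $A^\#$ has a small prime, Theorem \ref{esterle} provides a discontinuous homomorphism from $A^\#$. As $A$ is closed and of codimension one in $A^\#$, the restriction to $A$ is discontinuous in both cases.
\end{proof}

\begin{corollary} \label{model}
Let $W$ be a model of $\ZFC + \CH$, and let $c$ be a Cohen real over $W$. Then, in $W[c]$, every infinite-dimensional, commutative Banach algebra admits a discontinuous homomorphism into a Banach algebra and an incomplete algebra norm.
\end{corollary}

\begin{proof}
Cohen forcing is countable and therefore preserves \CH. Now combine Proposition \ref{cohen} and Theorem \ref{main}.
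\end{proof}

We emphasize that Corollary \ref{model} applies to all Banach algebras in $W[c]$, and not just to the completions of those from $W$.

\begin{corollary}
If \ZFC\ is consistent, then the statement that every infinite-dimensional, commutative Banach algebra admits a discontinuous homomorphism into a Banach algebra is independent of \ZFC. It is also consistent with \GCH.
\end{corollary}

\begin{proof}
Adding a Cohen real to a model of \GCH\ preserves \GCH, and the statement holds in the extension by Corollary \ref{model}. On the other hand, by the theorem of Solovay and Woodin (\cite{DW}), it is consistent with \ZFC\ that every homomorphism from $C[0,1]$ into a Banach algebra is continuous.
\end{proof}

\begin{remarks}
\item An extension by any positive number of Cohen reals is an extension of an intermediate model by a single one. It thus satisfies \Sp\ and the conclusion of Theorem \ref{dich}, no matter how large its continuum is.
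\item We do not know whether \Sp\ is a theorem of \ZFC. If it is, then \CH\ alone suffices in Theorem \ref{main}. Its restriction to graphs with $\cont^+$ vertices follows from \cite[Theorems 1 and 2]{KS1}. Its restriction to arbitrary graphs would rule out a positive answer to the last question in \cite{LH}, which asks for $f$-sparse graphs of arbitrarily large chromatic number for every $f$.
\item The principle \Sp\ was used only in Proposition \ref{radical}. Hence, if some model of \CH\ contains an infinite-dimensional, commutative Banach algebra all of whose homomorphisms are continuous, then it contains one that is radical, is not topologically nilpotent, has cardinality greater than $\cont$, and has a closed square of finite codimension.
\end{remarks}

\renewcommand{\baselinestretch}{1.0}
\begin{thebibliography}{99}

\bibitem{AS} G.\ R.\ Allan and A.\ M.\ Sinclair, Power factorization in Banach algebras with a bounded approximate identity. \emph{Studia Math.} \textbf{56} (1976), 31--38.

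\bibitem{dBE} N.\ G.\ de Bruijn and P.\ Erd\H{o}s, A colour problem for infinite graphs and a problem in the theory of relations. \emph{Indag.\ Math.} \textbf{13} (1951), 369--373.

\bibitem{Dal1} H.\ G.\ Dales, Discontinuous homomorphisms from topological algebras. \emph{Amer.\ J.\ Math.} \textbf{101} (1979), 635--646.

\bibitem{Dal2} H.\ G.\ Dales, A discontinuous homomorphism from $C(X)$. \emph{Amer.\ J.\ Math.} \textbf{101} (1979), 647--734.

\bibitem{Dal3} H.\ G.\ Dales, \emph{Banach Algebras and Automatic Continuity}. Clarendon Press, 2000.

\bibitem{DR} H.\ G.\ Dales and V.\ Runde, Discontinuous homomorphisms from non-commutative Banach algebras. \emph{Bull.\ London Math.\ Soc.} \textbf{29} (1997), 475--479.

\bibitem{DW} H.\ G.\ Dales and W.\ H.\ Woodin, \emph{An Introduction to Independence for Analysts}. Cambridge University Press, 1987.

\bibitem{Dix} P.\ G.\ Dixon, Topologically nilpotent Banach algebras and factorisation. \emph{Proc.\ Roy.\ Soc.\ Edinburgh Sect.\ A} \textbf{119} (1991), 329--341.

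\bibitem{Est1} J.\ Esterle, Injection de semi-groupes divisibles dans des alg\`ebres de convolution et construction d'homomorphismes discontinus de $C(K)$. \emph{Proc.\ London Math.\ Soc.}\ (3) \textbf{36} (1978), 59--85.

\bibitem{Est2} J.\ Esterle, Homomorphismes discontinus des alg\`ebres de Banach commutatives s\'eparables. \emph{Studia Math.} \textbf{66} (1979), 119--141.

\bibitem{Kap} I.\ Kaplansky, Normed algebras. \emph{Duke Math.\ J.} \textbf{16} (1949), 399--418.

\bibitem{KS1} P.\ Komj\'ath and S.\ Shelah, On Taylor's problem. \emph{Acta Math.\ Hungar.} \textbf{70} (1996), 217--225.

\bibitem{KS2} P.\ Komj\'ath and S.\ Shelah, Finite subgraphs of uncountably chromatic graphs. \emph{J.\ Graph Theory} \textbf{49} (2005), 28--38.

\bibitem{Kun} K.\ Kunen, \emph{Set Theory. An Introduction to Independence Proofs}. North-Holland, 1980.

\bibitem{LH} C.\ Lambie-Hanson, On the growth rate of chromatic numbers of finite subgraphs. \emph{Adv.\ Math.} \textbf{369} (2020), 107176; arXiv:1902.08177.

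\bibitem{Pha} H.\ L.\ Pham, The kernels of radical homomorphisms and intersections of prime ideals. \emph{Trans.\ Amer.\ Math.\ Soc.} \textbf{360} (2008), 1057--1088.

\end{thebibliography}
\end{document}
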